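\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\esf}{\mathbb{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\wt}{\widetilde}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{CMC foliations of Euclidean space with non-proper leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every sufficiently high dimension we construct a foliation of Euclidean space by complete minimal hypersurfaces, with no singular points and with bounded second fundamental form, in which an open set is filled by leaves that are not properly embedded. The foliation has closed transversals, leaves of infinite area in a ball, and a leaf that is not simply connected. The main step is the construction of an area-minimizing hypersurface whose associated family of symmetric minimizers, unlike a Hardt--Simon family, has no singular member.
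\end{abstract}

\section{Introduction.}

This paper concerns the global structure of codimension-one foliations of Euclidean space whose leaves have constant mean curvature, or \emph{CMC foliations}. As in~\cite{MPR2}, the foliation charts are only required to be continuous, while the leaves are smooth. Meeks~\cite{Me} showed that every CMC foliation of $\R^3$ consists of parallel planes. Meeks, P\'erez and Ros~\cite{MPR2} extended this classification to foliations with countably many singularities, by means of a universal curvature estimate and a removable singularity theorem.

The corresponding questions in higher dimensions were raised by Solomon~\cite{So} and in~\cite[Conjecture~5.1]{MPR1}. Sampaio and da Silva~\cite{SS} recently proved that every smooth CMC foliation of $\R^d$ is minimal. They deduced from the stable Bernstein theorems that its leaves are hyperplanes when $d\le7$. For $d\ge9$ there are non-flat examples, such as the vertical translates of the entire minimal graphs of Bombieri, De Giorgi and Giusti~\cite{BDG}.

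It remains to understand minimal foliations, and here the first question is whether the leaves must be properly embedded. A properly embedded leaf separates space and is calibrated by the normal field of the foliation. It is therefore an area-minimizing boundary, with Euclidean area growth and tangent cones at infinity. None of this is available for a non-proper leaf. Solomon's Bernstein problem is posed for proper leaves, whereas the conjecture in~\cite{MPR1} has no such hypothesis; see the discussion in~\cite{SS}. The leaves are proper in all published examples that we know of. We show that properness is not automatic.

\begin{theorem}\label{main}
For every sufficiently large $n$ there is a foliation $\cF$ of $\R^{n+2}$ by complete, real analytic minimal hypersurfaces with the following properties.
\begin{enumerate}
\item One leaf $Z$ is properly embedded and diffeomorphic to $\esf^1\times\R^n$.
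\item In one component of $\R^{n+2}-Z$, no leaf is properly embedded. Each of these leaves is diffeomorphic to $\R^{n+1}$, contains $Z$ in its closure, and has infinite area in every ball centered on $Z$. Every point of this component lies on a round circle transverse to $\cF$.
\item The leaves in the other component are area-minimizing boundaries.
\item There are a line $l$ and a constant $c$ such that the second fundamental form of the leaves satisfies $|\sigma_\cF|\le c/(1+{\rm dist}(\cdot,l))$.
\end{enumerate}
\end{theorem}

Thus there is no local area estimate for the leaves of a CMC foliation of Euclidean space, even under a curvature bound. Such a foliation need not be a topological product, nor the family of level sets of a continuous function.

In $\R^3$, a complete embedded minimal surface of finite topology is proper, by Colding and Minicozzi~\cite{CM}. For non-proper hypersurfaces in higher dimensions, and for conditions that exclude them, see~\cite{AM,AMT}. The difficulty in Theorem~\ref{main} lies less in producing one spiraling hypersurface than in completing it to a foliation of the whole space without singularities.

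To explain this we fix some notation. We write
\[
\R^{n+1}=\R^2\times\R^2\times\R^m\ni(x,y,z),\qquad n=m+3,\qquad G=O(2)\times O(2)\times O(m),
\]
and $r$ denotes the distance to the origin. A \emph{minimizer} is an open set with non-empty, area-minimizing boundary. Two sets are \emph{ordered} if one contains the other.

The non-proper leaves will spiral around $\{x=0\}$ inside a minimizer $U$ that avoids this axis. The natural way to fill the complement of $U$ is by minimizers ordered with $U$. When $\partial U$ is a leaf of a Hardt--Simon foliation~\cite{HS}, one of these is the singular cone itself. The next result says that this obstruction can be absent.

\begin{theorem}\label{gap}
If $m$ is sufficiently large, there is a $G$-invariant minimizer $U_0\subset\R^{n+1}$, whose closure is disjoint from $\{x=0\}$, such that every $G$-invariant minimizer ordered with $U_0$ has smooth boundary.
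\end{theorem}

In this example the only possible singular point is the origin, and it falls in a gap of the family of minimizers. After taking the product with $\R$, all gaps can be filled by minimal graphs.

Several ingredients are borrowed. Our cone is an elliptic counterpart of the self-shrinkers of Angenent, Ilmanen and Vel\'azquez~\cite{AIV}, with $-|z|^2$ in the role of time (compare~\cite{Il}). It is found by shooting near an unstable cone, as in Hsiang~\cite{Hs}. Our barriers are a variant of Lawlor's method~\cite{La}. Minimizers with prescribed asymptotics go back to~\cite{CHS,Ch}, and questions about their uniqueness are raised in~\cite{Wa}. The filling of gaps is in the spirit of Jenkins--Serrin~\cite{JS} and Bangert~\cite{Ba}. The proof of Theorem~\ref{gap} is a Rad\'o-type count of nodal domains, suggested by the zero number method for parabolic equations~\cite{BF}.

\begin{remark}
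The dimension we obtain is not explicit. We make no claim of transverse differentiability for $\cF$. The Bernstein problem for foliations of $\R^8$ is not settled here.
\end{remark}

Section~\ref{s2} lists the facts about minimizers that we use. In Section~\ref{s3} we construct the cone, and in Section~\ref{s4} the barriers. Section~\ref{s5} studies minimizers asymptotic to the cone, and Section~\ref{s6} proves Theorem~\ref{gap}. The spiraling leaves are produced in Section~\ref{s7}, and the foliation is assembled in Section~\ref{s8}.

\section{Area-minimizing boundaries.}\label{s2}

Minimizers are considered in flat manifolds. They are normalized so that $\partial W$ is the support of the perimeter measure, and $N$ denotes the inner unit normal. We use the following facts.

\begin{description}
\item[(M1)] (See~\cite{Gi,SWZ}.) A sequence of minimizers subconverges in $L^1_{\rm loc}$ to a minimizer, the empty set or the whole space. The boundaries converge locally in the Hausdorff sense, and smoothly near regular points of the limit. The regular part of $\partial W$ is analytic and stable. The singular set has codimension at least $7$ in $\partial W$, hence zero capacity. A point where $\partial W$ is touched from one side by a $C^2$ hypersurface is regular. A Plateau problem with prescribed exterior data has a smallest solution, and solutions reach a strictly convex part of the boundary of the domain only along the prescribed boundary.
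\item[(M2)] (Simon~\cite{Si}.) If two minimizers are ordered near a common boundary point, they coincide near that point.
\item[(M3)] (Bombieri--Giusti~\cite{BG}.) The regular part of each component of $\partial W$ is connected, and an entire minimizer in Euclidean space has connected boundary. A bounded, non-negative superharmonic function on the regular part near $p\in\partial W$ either vanishes near $p$ or has a positive lower bound near $p$.
\end{description}
In particular, distinct ordered entire minimizers have disjoint boundaries.

\begin{lemma}\label{killing}
Let $K$ be a Killing field with $K(p)\ne0$ and $\langle N,K\rangle\ge0$ near $p\in\partial W$. Then either $\langle N,K\rangle$ vanishes on the component of $\partial W$ through $p$, or $p$ is regular and $\langle N,K\rangle(p)>0$.
\end{lemma}
\begin{proof}
The function $\langle N,K\rangle$ is a Jacobi function, so it is superharmonic near $p$. If it vanishes near $p$, it vanishes on the component by analyticity. Otherwise it has a positive lower bound near $p$. Then a tangent cone at $p$ is a Lipschitz minimal graph, hence a hyperplane.
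\end{proof}

We also note that \emph{a $G$-invariant minimizer in $\R^{n+1}$ is regular wherever $z\neq0$}. Indeed, its tangent cones at such points are products of $\R^{m-1}$ with minimizing cones in $\R^5$.

\section{A minimal cone with a thin neck.}\label{s3}

Let $\ve=1/(m-1)$. Consider the cone
\[
|x|=\sqrt\ve\,|z|\,f(s),\qquad s=\frac{|y|}{\sqrt\ve\,|z|}.
\]
An invariant hypersurface is minimal when its quotient is stationary for area with the weight $|x||y||z|^{m-1}$. For our cone this condition reads
\begin{equation}\label{ode}
f''=B\Big(\frac1f-\frac{f'}s+sf'-f\Big),\qquad B=\frac{1+f'^2+\ve(sf'-f)^2}{1+\ve(s^2+f^2)}.
\end{equation}
For $\ve=0$ it is the self-shrinker equation. Let $f_\de$ be the unique solution with $f(0)=\de>0$ and $f'(0)=0$; it depends continuously on $(\de,\ve)$. With $u=f/s$, $p=f'$ and a dot for $d/d\log s$, equation (\ref{ode}) becomes
\begin{equation}\label{sys}
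\dot u=p-u,\qquad \dot p=B\big(u^{-1}-p+s^2(p-u)\big).
\end{equation}
The point $(1,1)$ is a rest point for all $s$ and $\ve$.

\begin{lemma}\label{osc}
There are constants $0<\de_1<\de_0<s_0<1$ such that the following holds for all $\ve\in[0,1]$ and $\de\in(0,\de_0]$.
\begin{enumerate}
\item $f_\de$ exists on $[0,3]$, $f_\de''(0)>0$, and $f'_\de>0$ on $(0,3]$. At $s=3$ we have $|u-1|,|p-1|<1/20$.
\item If $0<\de'<\de$, then $f_\de-f_{\de'}$ has at least five zeros in $(0,s_0)$, and all its zeros there are simple. A non-zero solution of the linearization of (\ref{ode}) at $f_\de$ also has at least five zeros in $(0,s_0)$.
\item There are $\de_\pm\in[\de_1,\de_0]$ whose solutions satisfy $u(3)=1$ and $\pm(p(3)-1)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $\de\to0$, the function $\de^{-1}f_\de(\de s)$ converges in $C^2$ on compact intervals, uniformly in $\ve$, to the solution of
\[
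F''=(1+F'^2)(1/F-F'/s),\qquad F(0)=1,\quad F'(0)=0.
\]
We have $F''(0)=1/2$. The trajectory of $F$ solves $\dot u=p-u$, $\dot p=(1+p^2)(u^{-1}-p)$, so $p>0$ for $s>0$. The squares $[1/M,M]^2$ are forward invariant, and the vector field divided by $1+p^2$ has negative divergence. The only rest point with $u>0$ is $(1,1)$, where the linearization is
\[
A=\begin{pmatrix}-1&1\\-2&-2\end{pmatrix},\qquad \langle AV,V\rangle<0,\quad \det(V,AV)<0\quad\text{for }V\ne0.
\]
By the Poincar\'e--Bendixson theorem, the trajectory tends to $(1,1)$.

The inequalities for $A$ give a small disk $D$ centered at $(1,1)$ and $s_0>0$ with the following property. For $s\le s_0$, the difference of two distinct solutions of (\ref{sys}) lying in $D$ decreases in length, and it turns clockwise with angular speed between two positive constants. The same holds for non-zero solutions of the linearized system. Shrink $D$ so that solutions lying in $D$ at $s_0$ stay within $1/20$ of $(1,1)$ up to $s=3$. Choose $\Lambda$ so that the trajectory of $F$ is interior to $D$ at $s=\Lambda$.

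If $\de_0$ is small, the trajectory of $f_\de$ lies in $D$ for $\Lambda\de\le s\le s_0$, which gives item~1. Making $\log(s_0/\Lambda\de_0)$ large gives the zeros in item~2. They are simple by uniqueness for (\ref{ode}).

Finally, at $s=\Lambda\de$ the vector $(u-1,p-1)$ is close to a fixed non-zero vector, and on $[s_0,3]$ its angular speed is bounded. Hence its argument at $s=3$ is a continuous function of $\de$ that tends to $-\infty$ as $\de\to0$, uniformly in $\ve$. At $\de=\de_0$ this argument is bounded uniformly in $\ve$. Item~3 follows.
\end{proof}

\begin{proposition}\label{cone}
For each $m\geq2$ there is $\de\in[\de_1,\de_0]$ such that $f_\de$ is defined on $[0,\infty)$ and generates a minimal cone $C$ with smooth, closed, embedded link $\Gamma\subset\esf^n$. Let $U_C$ be the side of $C$ where $|x|$ is larger, and let $N$ point into $U_C$. Then, with $c$ independent of $m$:
\begin{enumerate}
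\item On $\Gamma$ we have $x\ne0$ and $\langle N,x\rangle>0$. The principal curvature $\langle N,y\rangle/|y|^2$, extended continuously to $y=0$, is negative.
\item $|\sigma_\Gamma|^2\le cn$, and $\Gamma$ has an embedded tubular neighborhood of radius $1/(c\sqrt n)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $s\ge3$ put $q=s^2(p-u)$. Then $|q(3)|<1$ and
\[
u'=\frac q{s^3},\qquad q'=\frac qs+sB\big((1-s^{-2})q+u^{-1}-u\big).
\]
As long as $|q|\le1$, the solution continues, $|u-1|<1/9$ and $|u^{-1}-u|\le3|u-1|<1/3$. Hence $qq'>0$ when $|q|=1$. So the sets of $\de$ for which $q$ first reaches $1$, respectively $-1$, are open and disjoint.

For $\de=\de_\pm$ we have $|u-1|\le|q|/18$ as long as $|q|$ increases, and then $|q|'\ge|q|/s$. So $q$ reaches $\pm1$. Therefore some $\de$ between $\de_-$ and $\de_+$ has $|q|<1$ on $[3,\infty)$.

For this $\de$ we have $7/9<p<11/9$ on $[3,\infty)$. Since $(\de,\ve)$ lies in a fixed compact set,
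\begin{equation}\label{bounds}
c^{-1}(1+s)\le f\le c(1+s),\qquad 0\le f'\le \frac{cs}{1+s},\qquad |sf'-f|\le\frac c{1+s}.
\end{equation}
Near $z=0$ the cone is $|x|=|y|\,u(1/\zeta)$ with $\zeta=\sqrt\ve|z|/|y|$, and $\frac d{d\zeta}u(1/\zeta)=-q\zeta$. Its closure is thus a $C^1$ minimal graph across $\{z=0\}$, away from the origin, and so it is smooth. In the coordinates $(|x|,|y|,|z|)$, the normal $N$ is a positive multiple of $(1,-f',\sqrt\ve(sf'-f))$. This gives item~1.

The rotation orbits give the principal curvatures $\langle N,x\rangle/|x|^2$, $\langle N,y\rangle/|y|^2$ and, $m-1$ times, $\langle N,z\rangle/|z|^2$. By (\ref{bounds}) and $r\le c|z|(1+s)$, their absolute values on $\Gamma$ are at most $c\ve^{-1/2}$, $c\ve^{-1/2}$ and $c\ve^{1/2}$. By minimality the remaining one is at most $c\ve^{-1/2}$ in absolute value. This bounds $|\sigma_\Gamma|^2$ and the focal distance.

If the normal injectivity radius were less than the focal distance, some geodesic segment would locally minimize the distance between two pieces of $\Gamma$. Frankel's second variation argument excludes this, because $\Gamma$ is minimal and $\esf^n$ has positive Ricci curvature (see~\cite{Ho}).
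\end{proof}

The quotient $\Gamma/G$ is an arc from $\{y=0\}$ to $\{z=0\}$. Let $\lambda_1>\lambda_2>\cdots$ be the eigenvalues of $\Delta_\Gamma+|\sigma_\Gamma|^2+n-1$ on $G$-invariant functions. By Sturm--Liouville theory, the eigenfunction $\varphi_j$ has exactly $j-1$ zeros on the arc, all simple and interior. We take it positive at $y=0$.

Item~2 of Lemma~\ref{osc} provides a Jacobi function on a part of $\Gamma$ with four disjoint nodal intervals. Hence $\lambda_4\ge0$ and $\lambda_3>0$. Also $\lambda_1\le cn$. For large $m$ we can therefore define
\[
0<\mu_3<\mu_2<\mu_1<\beta:=n/2,\qquad \mu_j(n-\mu_j)=\lambda_j .
\]

\section{Barriers.}\label{s4}

Identify $\R^{n+1}-\{0\}$ with $\R\times\esf^n$ by $\tau=\log r$. In this section distances and derivatives refer to the product metric. A hypersurface with unit normal $\nu$ is minimal in $\R^{n+1}$ if and only if ${\rm div}\,\nu+n\langle\partial_\tau,\nu\rangle=0$.

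The \emph{graph} of a small function $w$ on part of $\R\times\Gamma$ is taken along the normal geodesics of $\Gamma$, and \emph{above} means towards $U_C$. Let $\cH(w)$ be the value of ${\rm div}\,\nu+n\langle\partial_\tau,\nu\rangle$ for the upward normal of the graph. Then
\[
\cH(w)=-Lw+Q(w),\qquad L=\partial_\tau^2+n\partial_\tau+\Delta_\Gamma+|\sigma_\Gamma|^2+n-1,
\]
where $Q$ is a smooth function of the $2$-jet of $w$ that vanishes to second order at $0$. The functions $J_j=e^{-\mu_j\tau}\varphi_j$ satisfy $LJ_j=0$.

\begin{lemma}\label{barrier}
If $m$ is large, there is $\eta>0$ with the following property. Let $\psi$ satisfy $|\nabla\psi-\partial_\tau|+|\nabla^2\psi|\le\eta$. Let $w$ be defined where $\psi\ge-1$, with $|w|_{C^2}\le\eta$ and $\cH(w)\ge0$. At points above the graph $S$ of $w$, let $d$ be the distance to $S$ and set
\[
\Phi=\psi+\beta^{-1}\log\sin\big(\min\{\beta d,\pi/2\}\big).
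\]
Then the restriction of $\Phi$ to the boundary of a minimizer has no local maximum at a point with $\psi>0$. The same holds below $S$ if $\cH(w)\le0$.
\end{lemma}
\begin{proof}
By Proposition~\ref{cone}, for $m$ large and $\eta$ small, $d$ is smooth on $\{0<d<2\pi/n\}$, and there $|\nabla^2d|^2\le cn$. Both $\partial_\tau d$ and $\nabla^2d(\partial_\tau,\partial_\tau)$ are $O(\eta)$, where $O(\eta)$ may depend on $m$. Along normal geodesics, the derivative of $\Delta d+n\partial_\tau d$ is $-|\nabla^2d|^2-{\rm Ric}(\nabla d,\nabla d)$. Hence
\[
\Delta d+n\partial_\tau d\ge-cnd .
\]

Suppose that $\Phi$ has a local maximum at a point with $\beta d\le\pi/2$. Then so does the smooth function $\psi+\beta^{-1}\log\sin\beta d\le\Phi$, which we again call $\Phi$. The point is regular by (M1). Its tangent space $P$ is orthogonal to $V=\sin(\beta d)\nabla\psi+\cos(\beta d)\nabla d$, and minimality gives
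\begin{equation}\label{mp}
{\rm tr}_P\nabla^2\Phi+n\partial_\tau\Phi\le0 .
\end{equation}
We have $|V|=1+O(\eta)$. The projection of $\nabla d$ to $P$ has squared length $(1+O(\eta))\sin^2\beta d$, and ${\rm tr}_P\nabla^2d=\Delta d+O(\eta)\sin^2\beta d$. Thus the left side of (\ref{mp}) equals
\[
n-\beta+\cot(\beta d)(\Delta d+n\partial_\tau d)+O(\eta)\ \ge\ \frac n2-2c-O(\eta)>0,
\]
a contradiction. Where $\beta d>\pi/2$ we have $\Phi=\psi$, and the left side of (\ref{mp}) is $n+O(\eta)>0$. The statement below $S$ follows by reversing the normal.
\end{proof}

From now on $m$ is fixed, and constants may depend on it. The lemma is local, so it also applies in covering spaces. Since $\Phi\le\psi$ and $\Phi\to-\infty$ at $S$, it has two consequences.

\begin{description}
\item[(B1)] Let $W$ be a minimizer in a bounded open set $\Omega$. Suppose that the closure of $\partial W\cap\Omega$ has no point of $\partial\Omega\cap\{\psi\ge0\}$ above $S$. Then $\Phi\le0$ on $\partial W\cap\Omega\cap\{\psi\ge0\}$. So every point of $\partial W\cap\Omega$ above $S$ with $\psi\ge1$ satisfies $d\le e^{-\beta\psi}$. The analogous statement holds below $S$.
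\item[(B2)] Take $w=0$ and $\psi=\tau+{\rm const}$. Then the boundary of a solution of the Plateau problem in a ball with data $U_C$ lies in $C$, so $U_C$ is a minimizer. Moreover, for every entire minimizer $W$, each component of $\partial W-C$ is unbounded.
\end{description}

\section{Minimizers asymptotic to the cone.}\label{s5}

Let $X_\mu$ and $Y_\mu$ be the spaces of $G$-invariant functions on a half-cylinder $[T,\infty)\times\Gamma$ whose $C^{2,1/2}$ norm, respectively $C^{0,1/2}$ norm, on $[\tau,\tau+1]\times\Gamma$ is $O(e^{-\mu\tau})$. Call $\mu$ \emph{indicial} if $\mu(n-\mu)=\lambda_j$ for some $j$. The only indicial values in $[\mu_3,n-\mu_1)$ are $\mu_3,\mu_2,\mu_1$.

We use two standard consequences of separation of variables~\cite{CHS,LM}. Let $\mu<\mu'$ be non-indicial.
\begin{description}
\item[(L1)] $L\colon X_\mu\to Y_\mu$ has a bounded right inverse.
\item[(L2)] If $v\in X_\mu$ and $Lv\in Y_{\mu'}$, then modulo $X_{\mu'}$, the function $v$ is a linear combination of the solutions $e^{-\kappa\tau}\varphi_j$ with $\kappa\in(\mu,\mu')$ indicial.
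\end{description}

\begin{definition}
$\cA$ is the class of $G$-invariant minimizers $W\subset\R^{n+1}$ that agree, outside a ball, with the region above the graph of a function $w_W\in X_\mu$, for some $\mu>0$.
\end{definition}

\begin{lemma}\label{shape}
If $W\in\cA$, then $\partial W$ is smooth away from the origin. On it, $\langle N,x\rangle>0$ where $x\ne0$, and $\langle N,y\rangle<0$ where $y\ne0$. There is a continuous function $g_W$ on $[0,\infty)^2$ such that
\begin{equation}\label{g}
W=\big\{|x|-|y|>g_W(\ell,R)\big\},\qquad \ell=\min\{|x|,|y|\},\quad R=|z|,
\end{equation}
and $\partial W$ is given by equality.
\end{lemma}
\begin{proof}
By item~1 of Proposition~\ref{cone}, the sign conditions hold outside a ball. By symmetry, the Jacobi function $N_1=\langle N,\partial_{x_1}\rangle$ vanishes on $\{x_1=0\}$. Let $\zeta=\min\{N_1,0\}$ on $\{x_1>0\}$ and $\zeta=0$ elsewhere. Then $\zeta$ is bounded and has bounded support.

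If $\chi$ is a cutoff function vanishing near the singular set, the second variation of $\zeta\chi$ is $\int\zeta^2|\nabla\chi|^2$. This can be made arbitrarily small. By stability and the Cauchy--Schwarz inequality, $\zeta$ is a weak solution of the Jacobi equation on the regular part. It vanishes near infinity, so $\zeta=0$ by unique continuation and (M3).

Now Lemma~\ref{killing} shows that points with $x\ne0$ are regular and satisfy $\langle N,x\rangle>0$. The argument for $y$ is the same. Points with $z\ne0$ are always regular.

For fixed $(\ell,R)$, the orbits form a curve parameterized by $|x|-|y|\in\R$. Along it, first $|y|$ decreases and then $|x|$ increases. The curve starts outside $\overline W$ and ends in $W$. By the sign conditions, $W$ is monotone along these curves and $\partial W$ contains no segment of them. So each curve meets $\partial W$ exactly once. Continuity of $g_W$ follows because $W$ and the complement of $\overline W$ are open.
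\end{proof}

\begin{lemma}\label{order}
Let $U\in\cA$ and let $W$ be a $G$-invariant minimizer. Then $W$ and $U$ are ordered if and only if $W\in\cA$ and $w_W-w_U\in X_\mu$ for some $\mu>\mu_2$. In particular, being ordered is an equivalence relation on $\cA$.
\end{lemma}
\begin{proof}
Suppose that they are ordered and distinct. Every blow-down of $W$ is ordered with $U_C$ and has the origin in its boundary, so it equals $U_C$ by (M2). Hence, near infinity, $W$ is the region above the graph of a function $w_W$ that tends smoothly to $0$.

The function $v=|w_W-w_U|$ is a positive solution of a linear equation whose coefficients tend to those of $L$. Let $I(\tau)=\int_\Gamma v\varphi_1$. By the Harnack inequality, if $\tau_i\to\infty$, the functions $v(\tau_i+\cdot)/I(\tau_i)$ subconverge to a positive solution of $L$ on $\R\times\Gamma$. Its $\varphi_1$-component is positive on all of $\R$. It is therefore a combination of $e^{-\mu_1\tau}$ and $e^{-(n-\mu_1)\tau}$ with non-negative coefficients. Thus $\limsup I(\tau+1)/I(\tau)\le e^{-\mu_1}$, and $v\in X_\mu$ for all $\mu<\mu_1$.

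Conversely, suppose that $v=w_W-w_U\in X_\mu$ with $\mu>\mu_2$. If $w_U,w_W\in X_\kappa$, then $Lv\in Y_{\mu+\kappa}$. Iterating (L2), we find that either $v$ is asymptotic to a non-zero multiple of $J_1$, or $v\in X_\mu$ for all $\mu<n-\mu_1$. After possibly exchanging $U$ and $W$, the positive part $v_+$ is $O(e^{-\mu\tau})$ in the Lipschitz norm for some $\mu>n/2$.

Let $\chi$ be a cutoff function that decreases from $1$ to $0$ on $[T,T+1]$. In this shell, replace the boundaries of $U\cap W$ and $U\cup W$ by the graphs of $w_U+\chi v_+$ and $w_W-\chi v_+$. Continue these sets by $U$ and $W$ outside the shell. In the shell, the sum of the two areas differs from that for $U$ and $W$ by $O(e^{nT}e^{-2\mu T})=o(1)$, because the first order terms cancel. Inside the shell, the sum of the perimeters of $U\cap W$ and $U\cup W$ is at most that of $U$ and $W$.

If a compact modification decreased the perimeter of $U\cup W$, we would thus contradict the minimality of $U$ or $W$ for large $T$. So $U\cup W$ is a minimizer. Its boundary meets $\partial U$ or $\partial W$, and (M2) shows that it equals $U$ or $W$.
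\end{proof}

\begin{lemma}\label{exterior}
For small $k=(k_1,k_2,k_3)\in\R^3$ there is a solution $w_k\in X_{\mu_3}$ of $\cH(w_k)=0$ on $\{\tau\ge0\}$, depending continuously on $k$, with $w_0=0$. If $j$ is the largest index with $k_j\ne0$, then $w_k-k_jJ_j\in X_\mu$ for some $\mu>\mu_j$.
\end{lemma}
\begin{proof}
Take $\alpha\in(0,\mu_3)$ smaller than the gaps between $\mu_3,\mu_2,\mu_1,n-\mu_1$. Let $w$ be a small solution in $X_{\mu_3}$. The function $w+k_jJ_j+v$ is a solution if
\[
Lv=Q(w+k_jJ_j+v)-Q(w).
\]
By (L1) and the contraction principle, this equation has a small solution $v\in X_{\mu_j+\alpha}$. It depends continuously on $(w,k_j)$ and vanishes if $k_j=0$. Starting from $w=0$, apply this for $j=3,2,1$ in turn.
\end{proof}

Let $\cZ(k)$ be the set of $G$-invariant minimizers that, in $\{\tau\ge2\}$, differ from the region above the graph of $w_k$ only within distance $e^{-\beta(\tau-1)}$ of that graph.

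This set is non-empty. Indeed, take the smallest solution of the Plateau problem in $\{\tau<T\}$ with this region as exterior data. It is $G$-invariant. Apply (B1) on both sides with $\psi=\tau-1$, and let $T\to\infty$.

By (M1) and Schauder estimates, each $U\in\cZ(k)$ lies in $\cA$, with $w_U-w_k\in X_\beta$. So any two elements of $\cZ(k)$ are ordered. If $k_i\to k$, then any sequence $U_i\in\cZ(k_i)$ subconverges to an element of $\cZ(k)$.

Fix a small $k_1>0$. By Lemma~\ref{order}, every $U\in\cZ(k_1,0,0)$ is ordered with $U_C$. Since $w_U>0$ near infinity, $\overline U\subset U_C\subset\{x\ne0\}$. By compactness and the uniform control in $\{\tau\ge2\}$, we can fix a small $\rho>0$ such that the sets
\[
\cZ_\xi=\cZ(k_1,\ \rho\cos\pi\xi,\ -\rho\sin\pi\xi),\qquad 0\le\xi\le1,
\]
satisfy
\begin{equation}\label{axis}
|x|\ge c(1+r)\quad\text{on every }U\in\cZ_\xi,\qquad\text{for some }c>0.
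\end{equation}

\section{Proof of Theorem~\ref{gap}.}\label{s6}

In view of (\ref{axis}) and Lemmas~\ref{shape} and~\ref{order}, the theorem follows from the next statement.

\begin{proposition}\label{miss}
There are $\xi\in[0,1]$ and $U_0\in\cZ_\xi$ such that no $G$-invariant minimizer ordered with $U_0$ has the origin in its boundary.
\end{proposition}

Suppose that the proposition fails. Then for each $\xi$ there is $W_\xi\in\cA$, ordered with all elements of $\cZ_\xi$, with $0\in\partial W_\xi$. Two such sets are ordered by Lemma~\ref{order}, so $W_\xi$ is unique by (M2). Compactness and uniqueness show that $W_\xi$ depends continuously on $\xi$. Hence $g_\xi:=g_{W_\xi}$ is jointly continuous in $(\xi,\ell,R)$.

By (\ref{g}), we can identify $\partial W_\xi/G$ with the quadrant $\{\ell,R\ge0\}$, whose corner is the origin. Its edges are $e=\{\ell=0\}$ and $e'=\{R=0\}$. Put
\[
h=g_\xi-g_{U_C},\qquad\text{where}\quad g_{U_C}(0,R)=\de\sqrt\ve\,R .
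\]
Then $h$ is positive above $C$ and negative below $C$.

For large $T$, the part $\{\tau\ge T\}$ of the quadrant is a half-strip $[T,\infty)\times\Gamma/G$. By Lemmas~\ref{order} and~\ref{exterior}, the zero set of $h$ cuts it into \emph{bands} running to infinity, one for each nodal interval of $\varphi_2$ or $\varphi_3$. Listed from $e$ to $e'$, their signs are
\[
(+,-)\ \text{ if }\xi=0,\qquad (-,+,-)\ \text{ if }0<\xi<1,\qquad (-,+)\ \text{ if }\xi=1 .
\]
We will use two properties of $h$.
\begin{description}
\item[(P1)] Every point where $h\ne0$ is joined to a band by a path on which $h\neq0$. This follows from (B2).
\item[(P2)] $h$ takes both signs in every neighborhood of the corner. Otherwise $W_\xi=U_C$ near the origin by (M2), and then everywhere by (M3).
\end{description}

\begin{assertion}\label{a1}
If $\xi=0$, then $h\ge0$ on $e$. If $\xi=1$, then $h\le0$ on $e$. If $\xi<1$ and $h(0,R_1)>0$, then $h(0,R)\ge0$ for all $R<R_1$.
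\end{assertion}
\begin{proof}
No path on which $h\ne0$ joins $e$ to the last band. Such a path could be continued to $e'$, and would then separate the corner from infinity. The points of the opposite sign given by (P2) would then violate (P1). Together with (P1), this proves the first two statements.

Now let $0<\xi<1$, and suppose that $h(0,R_2)<0$ with $R_2<R_1$. The point $(0,R_2)$ must be joined to the first band. Hence a negative path joins it to a point $(0,R_3)$ with $R_3>R_1$. This path separates $(0,R_1)$ from infinity, contradicting (P1).
\end{proof}

\begin{assertion}\label{a2}
It is impossible that $0\le g_\xi(0,R)\le\de\sqrt\ve\,R$ for all $R>0$.
\end{assertion}
\begin{proof}
Suppose that these inequalities hold, and let $\de'\in[0,\de]$ be a limit value of $g_\xi(0,R)/(\sqrt\ve R)$ as $R\to0$. A corresponding tangent cone $C'$ of $\partial W_\xi$ at the origin contains the rays with $y=0$ and $|x|=\de'\sqrt\ve|z|$. It is regular where $z\ne0$.

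If $\de'=0$, symmetry forces the normal of $C'$ at a point $(0,0,z)$ to be radial, which is impossible for a cone. So $\de'>0$. Along these rays the normal lies in the span of $x$ and $z$ and is orthogonal to the ray. Therefore $C'$ is locally generated by a solution of (\ref{ode}), which must be $f_{\de'}$. By analytic continuation, $C'$ contains the cone generated by $f_{\de'}|_{[0,s_0]}$.

If $\de'=\de$, then $C'=C$ by (M3). The densities of $\partial W_\xi$ at the origin and at infinity then agree. By the monotonicity formula $\partial W_\xi$ is a cone, hence $C$, which is false. So the limit values $\de'$ form a compact subset of $(0,\de)$.

It follows that for all small $R$, the rescaled slice $\{|z|=R\}$ of $\partial W_\xi/G$ starts at $e$ with an arc that is $C^1$-close to the graph of one of these functions $f_{\de'}|_{[0,s_0]}$. By item~2 of Lemma~\ref{osc}, the first four zeros of $h$ on the slice are simple, and so they vary continuously with $R$. Together with $e$ they delimit four intervals. The midpoints of these intervals trace four arcs that issue from the corner, in order, and on which $h$ has alternating signs.

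Continue each arc to the cross-section $\{\tau=T\}$, using (P1). Remove a small rectangle at the corner that misses the continuations and meets each arc in an initial segment. Consecutive paths are disjoint, since they have opposite signs. By the Jordan curve theorem, the four paths reach $\{\tau=T\}$ in the same order. But $h$ changes sign at most twice on $\{\tau=T\}$, a contradiction.
\end{proof}

We now finish the proof of Proposition~\ref{miss}. The set
\[
\Xi=\{\xi\in[0,1]\ :\ g_\xi(0,R)\ge0\ \text{ for all }R>0\}
\]
is closed. By Assertions~\ref{a1} and~\ref{a2}, $0\in\Xi$ and $1\notin\Xi$. We will reach a contradiction by showing that $\Xi$ is open.

First, there is $R_0$ such that $g_\xi(0,R)>0$ for all $\xi$ and all $R\ge R_0$. Indeed, if $R_i\to\infty$ and the $\xi_i$ are arbitrary, any limit of $R_i^{-1}W_{\xi_i}$ is ordered with $U_C$ and has the origin in its boundary. So it equals $U_C$.

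Let $\xi\in\Xi$. Then $g_\xi(0,R)>0$ for all $R>0$. For otherwise $\partial W_\xi$ contains a point $(0,0,z)$ with $z\ne0$, where its normal is radial. Nearby points of the same ray then lie in $W_\xi$, and there $g_\xi(0,\cdot)<0$.

By Assertion~\ref{a2}, there is $R_1$ with $h(0,R_1)>0$. If $\xi'$ is close to $\xi$, then $\xi'<1$, this inequality persists, and $g_{\xi'}(0,\cdot)>0$ on $[R_1,\infty)$. By Assertion~\ref{a1}, $g_{\xi'}(0,R)\ge\de\sqrt\ve R$ for $R<R_1$. Hence $\xi'\in\Xi$. This proves Proposition~\ref{miss} and Theorem~\ref{gap}.\qed

\section{Spiraling leaves.}\label{s7}

Let $\wt M$ be the universal cover of $\{x\ne0\}\subset\R^{n+1}$, and let $\theta\in\R$ be the polar angle of $x$. A tilde denotes the lift of a set to $\wt M$. Translations in $\theta$ are called \emph{shifts}. Let $U_0$ be as in Proposition~\ref{miss}.

\begin{lemma}\label{lift}
The lifts of $U_0$ and $U_C$ are minimizers in $\wt M$. Conversely, let $V$ be a $G$-invariant subset of $U_0$ or of $U_C$. If $\wt V$ is a minimizer in $\wt M$, then $V$ is a minimizer in $\R^{n+1}$.
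\end{lemma}
\begin{proof}
The perimeter of a competitor in $\wt M$ is at least the integral in $\theta$ of the perimeters of its slices, weighted by $|x|$. Each slice generates a rotationally invariant competitor in $\R^{n+1}$. This proves the first statement.

For the second, suppose that a compact modification $V'$ of $V$ has less perimeter. Intersecting $V'$ with the minimizer $U_0$ or $U_C$ does not increase perimeter. We may also replace $V'$ by $V$ in a small ball around the origin, at an arbitrarily small cost. Then $V'$ and $V$ differ in a compact subset of $\{x\ne0\}$. Replacing $\wt V$ by $\wt{V'}$ on $\{|\theta|<\pi j\}$ saves an amount proportional to $j$, while the two cuts have bounded cost. This is impossible for large $j$.
\end{proof}

\begin{proposition}\label{spiral}
There are a $G$-invariant minimizer $U\subset U_0$ and a smooth function $\Theta$ on $U/SO(2)$ such that $E=\{\theta<\Theta\}\subset\wt U$ is a minimizer in $\wt M$, with boundary $\{\theta=\Theta\}$. Moreover, $|\Theta|\to\infty$ at every point of $\partial U$. Here $SO(2)$ rotates $x$.
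\end{proposition}
\begin{proof}
\emph{Step 1: barriers.} Fix $\alpha$ with $0<\alpha<\min\{\mu_3,n-2\mu_1\}$. For small $a>0$, let $\lambda$ and $\varphi>0$ be the top eigenvalue and eigenfunction of $\Delta_\Gamma+|\sigma_\Gamma|^2+n-1+a^2|x|^{-2}$ on $\Gamma$. Define $\mu\in(\mu_1,\beta)$ by $\mu(n-\mu)=\lambda$, and put $b=a/\mu$. Set
\[
J=e^{-\mu(\tau-b\theta)}\varphi,\qquad \psi=\tau-\tau_0-b\sqrt{1+\theta^2},\qquad w^\pm=w_{U_0}+J(1\pm e^{-\alpha\psi}).
\]
Then $LJ=0$ on the cover of $\R\times\Gamma$, and
\[
L(Je^{-\alpha\psi})=-\big(\alpha(n-2\mu-\alpha)+O(b)\big)Je^{-\alpha\psi}.
\]
Fix $a$ so small that the factor in parentheses has a positive lower bound, and that $\psi$ satisfies the hypothesis of Lemma~\ref{barrier} on $\wt U_0$ and near the cone. This is possible because $|x|\ge cr$ there.

On $\{\psi\ge-1\}$, the $2$-jets of $w_{U_0}$ and $J$ are $O(e^{-\mu_3(\tau_0+\psi)})$. Hence
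\[
|Q(w^\pm)-Q(w_{U_0})|\le c\,e^{-\mu_3\tau_0}Je^{-\alpha\psi}.
\]
For large $\tau_0$ it follows that $|w^\pm|_{C^2}\le\eta$ and $\pm\cH(w^\pm)\ge0$ on $\{\psi\ge-1\}$.

\emph{Step 2: a monotone minimizer.} Given a large $T$, choose $\theta_0$ so that $\psi<0$ on $\{\tau\le T,\ |\theta|\ge\theta_0\}$. Let $F_-$ be the union of $\wt U_0\cap\{\theta\le-\theta_0\}$ with the part of $\wt U_0\cap\{\tau\ge T,\ \tau-b\theta\ge\tau_0-1\}$ that lies above the graph of $w_{U_0}+J$. Let
\[
F_+=F_-\cup\big(\wt U_0\cap\{\tau<T,\ \theta<\theta_0\}\big).
\]
By (\ref{axis}), $F_+-F_-$ is relatively compact in $\wt M$. Let $E_T$ be the smallest set of least perimeter subject to $F_-\subset E_T\subset F_+$. It is invariant under $O(2)\times O(m)$ acting on $(y,z)$.

Negative shifts map each of $F_\pm$ into itself. If $E'$ is a negative shift of $E_T$, then $E_T\cup E'$ is admissible for the original problem and $E_T\cap E'$ is admissible for the shifted one. By submodularity of perimeter, both are solutions. Since $E'$ is the smallest solution of its problem, $E'\subset E_T$.

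Since $\wt U_0$ is a minimizer, intersecting a competitor with $\wt U_0$ does not increase its perimeter. So $E_T$ minimizes without constraint in $\{\tau<T,\ |\theta|<\theta_0\}$. By (M1), its boundary reaches $\{\tau=T,\ \psi\ge0\}$ only along the graph of $w_{U_0}+J$, which lies between the graphs of $w^\pm$.

Apply (B1) to $w^+$ and $w^-$, and let $T\to\infty$ along a subsequence. We obtain a minimizer $E\subset\wt U_0$ in $\wt M$ that is mapped into itself by negative shifts. In $\{\psi\ge1\}$, it contains the points more than $e^{-\beta\psi}$ above the graph of $w^+$. It omits the points more than $e^{-\beta\psi}$ below the graph of $w^-$.

\emph{Step 3: the limits of the shifts.} As the shift parameter tends to $+\infty$, the shifts of $E$ increase to the lift of a non-empty $G$-invariant set $U\subset U_0$. By Lemma~\ref{lift}, $U$ is a minimizer. As it tends to $-\infty$, they decrease to the lift of a set $V\subset U_0$ that is empty or a minimizer.

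We claim that $V$ is empty. On $\{\theta\ge0,\ \psi=\psi_1\}$ we have $J\ge ce^{-\mu\psi_1}$. Since $\mu<\beta$, we can fix $\psi_1$ so large that $J(1-e^{-\alpha\psi_1})-2e^{-\beta\psi_1}$ has a positive lower bound there. As $w_{U_0}\to0$, the set $E$ omits points at a fixed positive height above $C$ with $\tau$ arbitrarily large. The same is true of $V$. But a non-empty $V$ would belong to $\cA$ by Lemma~\ref{order}, and would contain such points. This proves the claim.

A shift-invariant component of $\partial E$ would lie in $\partial\wt V$, so there is none. By Lemma~\ref{killing}, $\partial E$ is smooth and transverse to $\partial_\theta$. It therefore lies in $\wt U$. Each $\theta$-line in $\wt U$ passes from $E$ to its complement, so it meets $\partial E$ exactly once. Thus $\partial E=\{\theta=\Theta\}$. Since $\partial E$ is closed in $\wt M$ and disjoint from $\partial\wt U$, we have $|\Theta|\to\infty$ at $\partial U$.
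\end{proof}

\section{Proof of Theorem~\ref{main}.}\label{s8}

Let $U$ and $\Theta$ be given by Proposition~\ref{spiral}. By Lemma~\ref{order}, $U\in\cA$, and every $G$-invariant minimizer ordered with $U$ is ordered with $U_0$. By Proposition~\ref{miss} and Lemma~\ref{shape}:
\begin{equation}\label{smooth}
\text{every $G$-invariant minimizer ordered with $U$ has smooth boundary.}
\end{equation}
By Lemma~\ref{shape} and (\ref{axis}), $U=\{|x|>\varrho(y,z)\}$ for a smooth positive function $\varrho$ on $\R^{n-1}$. Hence $\partial U$ is diffeomorphic to $\esf^1\times\R^{n-1}$, and $U/SO(2)$ is diffeomorphic to $\R^n$.

Write $\R^{n+2}=\R^{n+1}\times\R$, with last coordinate $t$. We take $Z=\partial U\times\R$ and $l=\{0\}\times\R$.

\begin{assertion}\label{inside}
$U\times\R$ is partitioned into complete minimal hypersurfaces that are diffeomorphic to $\R^{n+1}$, contain $Z$ in their closures, and are transverse to the circles of the rotation in $x$.
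\end{assertion}
\begin{proof}
For $\gamma\in\R/2\pi\mathbb Z$ let $\Sigma_\gamma=\{\theta\equiv\Theta+\gamma \bmod 2\pi\}\subset U$. These hypersurfaces are minimal, and each meets every circle orbit in $U$ once and transversely. So they partition $U$ and are diffeomorphic to $U/SO(2)$.

Each is isometric to $\partial E$. This is a closed subset of the closure of $\wt U$, which is complete by (\ref{axis}). Since $|\Theta|\to\infty$ at $\partial U$, each $\Sigma_\gamma$ winds infinitely often as it approaches any orbit in $\partial U$. So it accumulates at every point of $\partial U$. The hypersurfaces $\Sigma_\gamma\times\R$ have the stated properties.
\end{proof}

\begin{assertion}\label{outside}
There is a totally ordered family $\cG$ of minimizers in $\R^{n+2}$ that contains $U\times\R$ and whose boundaries are smooth and partition $\R^{n+2}$. The family is invariant under vertical translations, and contains every minimizer that is a limit of its members. Each member is $G$-invariant and is mapped into itself by downward translations.
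\end{assertion}
\begin{proof}
Let $D$ be the signed distance to $\partial U$, positive in $U$, and let $B\subset\R^{n+1}$ be a ball centered at the origin. For $j\in\mathbb N$, let $v_j$ solve the minimal surface equation in $B$ with boundary values $jD$. This solution is unique, hence $G$-invariant.

The functions $v_j/j$ subconverge in $L^1$ to a function $v$ that minimizes $\int_B|\nabla v|+\int_{\partial B}|v-D|$. By the coarea formula, both $\{v>0\}$ and $\{v\ge0\}$ solve the Plateau problem in $B$ with exterior data $U$. That problem has only the solution $U$: any solution, continued by $U$, is an entire minimizer, and so it equals $U$ by (M3). Hence the subgraphs $\{t<v_j\}$ converge to $U\times\R$ in $B\times\R$.

By a diagonal argument, there are invariant minimal graphs over an exhausting sequence of balls whose subgraphs converge to $U\times\R$. For each of them, consider the totally ordered family of all vertical translates of its subgraph. Pass to a subsequence along which these families converge in the Hausdorff distance associated with a metric for $L^1_{\rm loc}$ convergence. Let $\cG$ be the limit family, with the empty set and the whole space removed.

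By (M1), the members of $\cG$ are minimizers and their boundaries cover $\R^{n+2}$. Distinct members have disjoint boundaries by (M2). The ordering, invariance and closure properties pass to the limit.

It remains to check smoothness. By Lemma~\ref{killing}, a member of $\cG$ either has smooth boundary or is a cylinder $W\times\R$. In the second case $W$ is a $G$-invariant minimizer ordered with $U$, so (\ref{smooth}) applies.
\end{proof}

Let $\cF$ consist of the hypersurfaces $\Sigma_\gamma\times\R$ and the boundaries of those members of $\cG$ that contain $U\times\R$. The latter partition the complement of $U\times\R$. So $\cF$ is a partition of $\R^{n+2}$ into complete, connected, analytic minimal hypersurfaces.

\begin{assertion}\label{curv}
There is a constant $c$ such that $|\sigma_\cF|(p,t)\le c/(1+|p|)$ for all $(p,t)\in\R^{n+1}\times\R$.
\end{assertion}
\begin{proof}
Suppose that $(1+|p_i|)\,|\sigma_\cF|(p_i,t_i)\to\infty$. We may assume that $t_i=0$. After passing to a subsequence, either all the leaves involved bound members of $\cG$, or all are spiraling leaves. In the second case we work in $\wt M$ with shifts of $E$, and arrange that $\theta(p_i)=0$.

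Rescale by $(1+|p_i|)^{-1}$ and pass to a limit minimizer $E_\infty$. By (M1), the limit $p_\infty$ of the base points is a singular point of $\partial E_\infty$. In the second case $p_\infty\in\wt M$, by (\ref{axis}).

If $|p_i|$ is bounded, then up to scaling $E_\infty$ is a member of $\cG$, a shift of $E$, or $\wt U$. All of these have smooth boundary, a contradiction.

If $|p_i|\to\infty$, then $|p_\infty|=1$ and $E_\infty$ is ordered with $U_C\times\R$, or contained in $\wt U_C$. It is monotone under vertical translations, or under shifts. By Lemma~\ref{killing}, the component of $\partial E_\infty$ through $p_\infty$ is invariant under these motions. By (M2), $E_\infty$ agrees near $p_\infty$ with the union of its own translates, or of its own shifts. This union has the form $W\times\R$, or $\wt W$. Here $W$ is a $G$-invariant minimizer in $\R^{n+1}$ ordered with $U_C$; in the second case we use Lemma~\ref{lift}. By Lemmas~\ref{order} and~\ref{shape}, $\partial W$ is smooth away from the origin. This is again a contradiction.
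\end{proof}

By Assertion~\ref{curv}, the members of $\cF$ contain graphs of a uniform size around each of their points. These graphs do not cross. So near any given point they are graphs over a common hyperplane, they are ordered by their intersections with a fixed normal segment, and they depend continuously on the point of intersection. This provides foliation charts, and $\cF$ is a foliation.

A spiraling leaf is closed in $U\times\R$ and accumulates on $Z$. In any ball centered on $Z$ it therefore contains infinitely many disjoint graphs of a fixed size, and so it has infinite area there. The remaining statements of Theorem~\ref{main} are contained in Assertions~\ref{inside}, \ref{outside} and~\ref{curv}. Since $n=m+3$ and $m$ is any sufficiently large integer, the proof is complete.\qed

\end{document}
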